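\documentclass[reqno,10pt]{amsart}
\usepackage{amsmath,amssymb,esint,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\T}{\mathfrak{T}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\eps}{\varepsilon}
\allowdisplaybreaks

\begin{document}

\title[Maximal Sobolev regularity for nonlocal problems]{Maximal Sobolev regularity for fractional and mixed local and nonlocal $q$-Laplace equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Calder\'on--Zygmund estimates; fractional $q$-Laplacian; mixed local and nonlocal equations; square functions}

\begin{abstract}
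We prove Calder\'on--Zygmund estimates of maximal order for the fractional $q$-Laplacian, for every $q\in(1,\infty)$. If $sq>q-1$ and $(-\Delta_q)^su\in L^m_{\loc}$ with $1<m\le2$, then the stress $|\nabla u|^{q-2}\nabla u$ belongs to the Bessel potential space $H^{sq-q+1,m}_{\loc}$. For $m=2$ and $q\ge2$ the corresponding estimate on $\R^n$ is two-sided. These results follow from a nonlinear square function estimate that holds for all $s\in(0,1)$ and has a weak-type endpoint for measure data. They are nonlocal counterparts of the second-order estimates of Cianchi--Maz'ya and De Filippis--Kuusi--Mingione. On $\R^n$ we also treat $-\Delta_p+(-\Delta_q)^s$, with no relation between $p$, $q$ and $s$. The proof combines a Bochner identity on parallelograms, affine approximation, and a penalized comparison problem.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the maximal Sobolev regularity of weak solutions to
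\begin{equation}\label{main}
\mathcal Lu:=-A\Delta_pu+(-\Delta_q)^su=f\quad\text{in }\Omega,
\end{equation}
where
\[
s\in(0,1),\qquad 1<p,q<\infty,\qquad A\ge0,
\]
and $\Omega\subset\R^n$, $n\ge2$, is open. Here $\Delta_pu=\operatorname{div}(|\nabla u|^{p-2}\nabla u)$ and
\[
(-\Delta_q)^su(x)=2\,\mathrm{P.V.}\int_{\R^n}\frac{|u(x)-u(y)|^{q-2}(u(x)-u(y))}{|x-y|^{n+sq}}\,dy .
\]
Our main case is $A=0$, where no local operator helps.

For the fractional Laplacian, $f\in L^m$ gives $u$ exactly $2s$ derivatives in $L^m$. We look for the nonlinear form of this statement. Put
\[
\theta:=sq-q+1\in(1-q,1),\qquad \sigma:=|\nabla u|^{q-2}\nabla u .
\]
Under dilations and under multiplication of $u$ by constants, $(-\Delta_q)^su$ behaves like a derivative of order $\theta$ of the stress $\sigma$. The question is whether the equation controls all derivatives of $\sigma$ of that order.

\subsection{Overview of related results}

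For the local equation $-\Delta_pu=f$, the following is known about the stress $|\nabla u|^{p-2}\nabla u$.
\begin{itemize}
\item It belongs to $W^{1,2}_{\loc}$ if and only if $f\in L^2_{\loc}$, by Cianchi and Maz'ya \cite{CM18}.
\item It belongs to $W^{\alpha,1}_{\loc}$ for all $\alpha<1$ when $f$ is a measure and $p>2-1/n$, by Avelin, Kuusi and Mingione \cite{AKM18}.
\item It belongs to $W^{1,m}_{\loc}$ when $f\in L^m_{\loc}$ and $1<m<2+\eps$, by De Filippis, Kuusi and Mingione \cite{DKM26}. For measure data its approximate gradient is in weak $L^1$.
\end{itemize}

For the fractional equation, higher differentiability was obtained through difference quotients by Brasco and Lindgren \cite{BL17}, by Diening, Kim, Lee and Nowak \cite{DKLN25}, and by B\"ogelein et al.\ \cite{BDL25}. Higher H\"older regularity is due to Brasco, Lindgren and Schikorra \cite{BLS18}. When $f=0$, the gradient is H\"older continuous for $2\le q<2/(1-s)$ by Giovagnoli, Jesus and Silvestre \cite{GJS25}, and for $q<2$, $sq>q-1$ by Zhang \cite{Z26}. The measure data theory goes back to Kuusi, Mingione and Sire \cite{KMS15}. Calder\'on--Zygmund type estimates were proved by Diening and Nowak \cite{DN25} and, for $q<2$, by Sen and Sk \cite{SS26}. At the gradient level, B\"ogelein, Duzaar, Liao and Moring \cite{BDLM26} found the sharp integrability for Lebesgue data, and Li and Zhang \cite{LZ26} obtained gradient estimates in the superquadratic regime. To our knowledge, the estimate of order $\theta$ for the stress was not known for any $q\neq2$.

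For mixed equations with $sq<p$, gradient H\"older continuity was proved by De Filippis and Mingione \cite{DM24}. Our starting point is the work of Fang, Li and Zhang \cite{FLZ25}. For $f=0$ and $sq<p\le q$, they showed that bounded solutions satisfy $|\nabla u|^{(p-2)/2}\nabla u\in W^{1,2}_{\loc}$ if $p\ge2$, and that Lipschitz solutions are in $W^{2,2}_{\loc}$ if $p\le2$. Their regularity comes from the local operator, and they contrast it with the purely fractional case.

\subsection{Main results}

The argument has three steps. First, we write $\|(-\Delta_q)^su\|_{L^2}^2$ as the integral of a nonnegative quantity over all parallelograms. The symmetrization is the one used in Bochner identities for jump processes \cite{BCDP06}. Second, we show that this quantity controls the distance from $u$ to affine functions, summed over all scales. This is a nonlinear version of Dorronsoro's square function \cite{D85}. Third, we pass below $L^2$ by comparing $u$ with the minimizer of an $L^1$-penalized energy. We take this comparison problem from \cite{DKM26}. There the two stresses have the same derivative on the contact set. That fails for a nonlocal operator, and we replace it by a bound on the flux through the boundary of the contact set.

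We use the notation
\[
\T(u;x_0,R)=\int_{\R^n}\frac{|u(y)|^{q-1}}{(R+|y-x_0|)^{n+sq}}\,dy
\]
and, when $0<\theta<1$ and $0<R\le\infty$,
\[
S_RF(x)=\Big(\int_0^R\Big(r^{-\theta}\fint_{B_r(x)}|F(y)-F(x)|\,dy\Big)^2\frac{dr}r\Big)^{1/2}.
\]
By Strichartz's theorem \cite{S67}, for $1<m<\infty$ the Bessel potential space $H^{\theta,m}(\R^n)$ consists of those $F\in L^m$ with $S_\infty F\in L^m$.

\begin{theorem}\label{th1}
Let $A=0$, $1<q<\infty$, $sq>q-1$ and $1<m\le2$. Let $u$ be a weak solution of \eqref{main} with $f\in L^m_{\loc}(\Omega)$. Then $u$ is approximately differentiable almost everywhere in $\Omega$, its approximate gradient is a weak gradient if $m(q-1)>1$, and
\[
|\nabla u|^{q-2}\nabla u\in H^{sq-q+1,\,m}_{\loc}(\Omega;\R^n).
\]
Moreover, for $B_{8R}(x_0)\subset\subset\Omega$ and $C=C(n,s,q,m)$,
\[
\Big(\fint_{B_R(x_0)}(S_R\sigma)^m\,dx\Big)^{1/m}\le C\Big(\fint_{B_{4R}(x_0)}|f|^m\,dx\Big)^{1/m}+C\,\T(u;x_0,R).
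\]
\end{theorem}

By the Sobolev embedding, this contains the sharp gradient integrability $|\nabla u|^{q-1}\in L^{nm/(n-\theta m)}_{\loc}$ for $m\le2$.

Theorem \ref{th1} follows from an estimate that holds for every $s$. For $a,t\ge0$ let $\phi_a(t)=(a+t)^{q-2}t$, with $\phi_a(0)=0$. Define
\begin{gather*}
\beta_u(x,r)=\inf_{\ell\text{ affine}}\fint_{B_r(x)}\phi_{|\nabla\ell|}\Big(\frac{|u-\ell|}{r}\Big)dy,\\
\G_Ru(x)=\Big(\int_0^R\big(r^{-\theta}\beta_u(x,r)\big)^2\frac{dr}r\Big)^{1/2}.
\end{gather*}

\begin{theorem}\label{th2}
Let $A=0$, $1<q<\infty$ and $s\in(0,1)$. Let $u$ be a weak solution of \eqref{main} with $f\in L^1_{\loc}(\Omega)$, and let $B_{4R}=B_{4R}(x_0)\subset\subset\Omega$.
\begin{itemize}
\item[(i)] If $1<m\le2$, then, with $C=C(n,s,q,m)$,
\[
\Big(\fint_{B_R}(\G_Ru)^m\,dx\Big)^{1/m}\le C\Big(\fint_{B_{2R}}|f|^m\,dx\Big)^{1/m}+C\,\T(u;x_0,R).
\]
\item[(ii)] With $C=C(n,s,q)$,
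\[
\sup_{\lambda>0}\lambda\,\frac{|B_R\cap\{\G_Ru>\lambda\}|}{|B_R|}\le C\fint_{B_{2R}}|f|\,dx+C\,\T(u;x_0,R).
\]
\item[(iii)] If $sq<q-1$, both estimates hold with $\G_Ru$ replaced by
\[
\mathcal O_Ru(x)=\Big(\int_0^R\Big(r^{-sq}\inf_{c\in\R}\fint_{B_r(x)}|u-c|^{q-1}dy\Big)^2\frac{dr}r\Big)^{1/2}.
\]
\end{itemize}
\end{theorem}

The right-hand sides do not involve the energy of $u$. For this reason the estimates pass to solutions obtained as limits of approximations, including those with measure data; see Remark \ref{sola}.

In the whole space there are no lower order terms, and any local $p$-Laplacian may be added. We say that $u\in L^q_{\loc}(\R^n)$ has \emph{finite energy} if $[u]_{W^{s,q}(\R^n)}<\infty$ and, in case $A>0$, $\nabla u\in L^p(\R^n)$.

\begin{theorem}\label{th3}
Let $A\ge0$, $1<p,q<\infty$, $s\in(0,1)$ and $1<m\le2$. Let $u$ be a finite energy weak solution of \eqref{main} in $\R^n$ with $f\in L^m(\R^n)$. Then
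\[
\|\G_\infty u\|_{L^m}+\|(-\Delta_q)^su\|_{L^m}+A\|\Delta_pu\|_{L^m}\le C(n,s,q,m)\|f\|_{L^m}.
\]
If $sq>q-1$, then also $\|S_\infty\sigma\|_{L^m}\le C\|f\|_{L^m}$. If $A>0$, then $|\nabla u|^{p-2}\nabla u\in W^{1,m}_{\loc}(\R^n;\R^n)$.
\end{theorem}

Thus each operator in \eqref{main} has its own maximal regularity, whichever of the two dominates. Our last result shows that the conclusion of Theorem \ref{th1} is exact.

\begin{theorem}\label{th4}
Let $q\ge2$, $sq>q-1$, and let $u\in L^q_{\loc}(\R^n)$ satisfy $[u]_{W^{s,q}(\R^n)}<\infty$. Then $(-\Delta_q)^su\in L^2(\R^n)$ if and only if $u\in W^{1,1}_{\loc}(\R^n)$ and $[\sigma]_{W^{\theta,2}(\R^n)}<\infty$. In that case, with $C=C(n,s,q)$,
\[
C^{-1}\|(-\Delta_q)^su\|_{L^2}\le\big[|\nabla u|^{q-2}\nabla u\big]_{W^{sq-q+1,2}(\R^n)}\le C\|(-\Delta_q)^su\|_{L^2}.
\]
\end{theorem}

We do not treat $m>2$, and we do not track the constants as $s\to1$. Already the local estimate fails for large $m$ when $1<p<2$; see \cite[Remark 1.7]{DKM26}.

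Section \ref{sec2} contains notation and lemmas on affine approximation. Section \ref{sec3} treats square integrable data. Section \ref{sec4} treats $m<2$ and completes the proofs.

\section{Preliminaries}\label{sec2}

Unless stated otherwise, constants depend only on $n,s,q$, and $X\approx Y$ means $C^{-1}X\le Y\le CX$. We write
\[
J(\xi)=|\xi|^{q-2}\xi,\qquad \delta_hu(x)=u(x+h)-u(x),\qquad d\mu(h)=|h|^{-n-sq}dh,
\]
where $\xi$ is a number or a vector. We abbreviate $\T(u)=\T(u;0,1)$, and $L^{q-1}_{sq}(\R^n)$ is the space of functions with $\T(u)<\infty$. It contains all functions of finite energy. The Hardy--Littlewood maximal operator is denoted by $M$.

\begin{definition}
Let $f\in L^1_{\loc}(\Omega)$. A function $u\in W^{s,q}_{\loc}(\Omega)\cap L^{q-1}_{sq}(\R^n)$, belonging also to $W^{1,p}_{\loc}(\Omega)$ if $A>0$, is a weak solution of \eqref{main} if
\[
\langle\mathcal Lu,\varphi\rangle:=A\int|\nabla u|^{p-2}\nabla u\cdot\nabla\varphi\,dx+\iint J(\delta_hu)\,\delta_h\varphi\,d\mu(h)\,dx=\int f\varphi\,dx
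\]
for all $\varphi\in C_0^\infty(\Omega)$.
\end{definition}

By mollification, bounded functions of finite energy with compact support in $\Omega$ are admissible test functions. If $\Omega=\R^n$, $u$ has finite energy and $f\in L^m(\R^n)$, then a cut-off shows that every $\varphi\in L^1\cap L^\infty$ of finite energy is admissible.

The $\phi_a$ are, up to constants, the derivatives of the shifted $N$-functions of \cite{DE08}. Put $q_0=\min\{1,q-1\}$.

\begin{lemma}\label{phi}
Let $a,b,t,t'\ge0$, $0<\kappa\le1$ and $\eps>0$.
\begin{itemize}
\item[(i)] $\phi_a$ is an increasing bijection of $[0,\infty)$, and
\begin{gather*}
\phi_a(\kappa t)\le\kappa^{q_0}\phi_a(t),\qquad \phi_a(t+t')\le C\phi_a(t)+C\phi_a(t'),\\
t^{q-1}\le Ca^{q-1}+C\phi_a(t).
\end{gather*}
\item[(ii)] $|J(\xi)-J(\zeta)|\approx\phi_{|\xi|}(|\xi-\zeta|)$.
\item[(iii)] $\phi_a(t)\approx\phi_b(t)$ if $t\ge|a-b|$. In general, $\phi_b(t)\le C_\eps\phi_a(t)+\eps\phi_a(|a-b|)$.
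\end{itemize}
\end{lemma}

\begin{proof}
Part (i) follows because $t\phi_a'(t)/\phi_a(t)$ lies between $1$ and $q-1$, and $\phi_a(t)\approx t^{q-1}$ for $t\ge a$. Part (ii) is standard. If $t\ge\kappa|a-b|$, then $a+t$ and $b+t$ are comparable, with constants depending on $\kappa$. If $t<\kappa|a-b|$, then $\phi_b(t)\le\kappa^{q_0}\phi_b(|a-b|)\le C\kappa^{q_0}\phi_a(|a-b|)$. This gives (iii).
\end{proof}

For $B=B_r(x)$, let $e(u,\ell;B)$ denote the average in the definition of $\beta_u(x,r)$. By Lemma \ref{phi}(i),
\begin{equation}\label{mono}
e(u,\ell;B_r(x))\le Ce(u,\ell;B_{r'}(x'))\quad\text{if }B_r(x)\subset B_{r'}(x'),\ r'\le2r.
\end{equation}

\begin{lemma}\label{two}
Let $\ell,\ell'$ be affine, $B=B_r(x)$ and $d=r^{-1}\sup_B|\ell-\ell'|$. Then
\[
|J(\nabla\ell)-J(\nabla\ell')|\le C\phi_{|\nabla\ell|}(d)\le Ce(u,\ell;B)+Ce(u,\ell';B).
\]
\end{lemma}

\begin{proof}
We have $|\nabla\ell-\nabla\ell'|\le d$. This gives the first inequality, and also $\phi_{|\nabla\ell|}(d)\approx\phi_{|\nabla\ell'|}(d)$. On a cap of $B$ of measure $c(n)|B|$ we have $|\ell-\ell'|\ge dr/2$. At each point of the cap, one of $|u-\ell|$ and $|u-\ell'|$ is at least $dr/4$.
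\end{proof}

Taking $\ell'=0$ shows that the infimum defining $\beta_u$ is attained when $u\in L^{q-1}(B)$.

The next lemma is a Whitney type inequality. Since $\phi_a$ is concave for $q<2$, we cannot use a linear representation formula. We use instead the stability of the additive functional equation, in the manner of Hyers and Ulam.

\begin{lemma}\label{whitney}
For $a\ge0$ and $w\in L^{q-1}(B_{18})$ there is an affine function $\ell$ with
\[
\fint_{B_1}\phi_a(|w-\ell|)\,dx\le C\fint_{B_6}\fint_{B_6}\fint_{B_6}\phi_a(|\delta_h\delta_kw(x)|)\,dh\,dk\,dx.
\]
\end{lemma}

\begin{proof}
Let $\Theta$ be the triple average and write $\phi=\phi_a$. For $|h|\le2$, $h'\in B_1$ and $x,y\in B_3$,
\[
\delta_hw(x)-\delta_hw(y)=\delta_{h'}\delta_{x-y}w(y)+\delta_{h-h'}\delta_{x-y}w(y+h').
\]
Apply $\phi$, average over $x,y,h'$, and fix a suitable $y$. For \emph{every} $|h|\le2$ this gives a number $c(h)$ with
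\begin{equation}\label{ch}
\fint_{B_3}\phi(|\delta_hw-c(h)|)\,dx\le C\Theta .
\end{equation}
The function $c$ is bounded, since $\phi(|w|)$ is integrable. Using \eqref{ch} in the identity $\delta_{h+h'}w(x)=\delta_hw(x)+\delta_{h'}w(x+h)$, $x\in B_1$, we get
\begin{equation}\label{add}
|c(h+h')-c(h)-c(h')|\le t:=\phi^{-1}(C\Theta)\quad\text{if }|h|,|h'|,|h+h'|\le2.
\end{equation}
Subtract the same linear function from $w$ and $c$, so that $c(e_i)=0$ for $i=1,\dots,n$. Let $S=\sup_{0\le\tau\le1}|c(\tau e_i)|$. By \eqref{add}, $2c(\tau e_i)$ is within $t$ of $c(2\tau e_i)$. If $2\tau>1$, the latter is within $t$ of $c((2\tau-1)e_i)$. Hence $2S\le S+2t$, that is, $S\le2t$.

Also $|c(0)|\le t$ and $|c(h)+c(-h)|\le2t$. Adding coordinates one at a time, we find $|c(h)|\le Ct$ for all $|h|\le2$. Now \eqref{ch} yields $\fint_{B_1}\fint_{B_1}\phi(|w(x)-w(y)|)\,dx\,dy\le C\Theta$, and it remains to fix $y$.
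\end{proof}

We next record what $\G$ says at a single point. Fix $x$ and $\rho>0$. Let $r_j=2^{-j}\rho$ and $\beta_j=\beta_u(x,r_j)$, and let $\ell_j$ be a minimizer for $\beta_j$, with gradient $\xi_j$. By \eqref{mono} and Lemma \ref{two},
\begin{gather}
\sum_{j\ge0}(r_j^{-\theta}\beta_j)^2\le C\,\G_{2\rho}u(x)^2,\qquad |J(\xi_{j+1})-J(\xi_j)|\le C\beta_j,\label{dy}\\
|J(\xi_0)|+\beta_0\le C\rho^{1-q}\fint_{B_\rho(x)}|u|^{q-1}dy.\label{dy0}
\end{gather}
Therefore, by Lemma \ref{phi}(i),
\begin{equation}\label{osc}
r_j^{1-q}\fint_{B_{r_j}(x)}|u-\ell_j(x)|^{q-1}dy\le C\rho^{1-q}\fint_{B_\rho(x)}|u|^{q-1}dy+C\sum_{i\le j}\beta_i .
\end{equation}
Suppose that the right-hand side is at most $2^{j\tau}H$ for all $j$, where $0\le\tau<q-1$. Then $|\ell_{j+1}(x)-\ell_j(x)|^{q-1}\le C2^{j\tau}r_j^{q-1}H$, which decays geometrically. If $u$ is approximately continuous at $x$, it follows that $\ell_j(x)\to u(x)$ and
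\begin{equation}\label{point}
\fint_{B_{r_j}(x)}|u-u(x)|^{q-1}dy\le C2^{j\tau}r_j^{q-1}H .
\end{equation}

The error terms in our interior estimates will be expressed through
\[
\Gamma u(x)=\int|\delta_hu(x)|^{q-1}\min\{1,|h|\}\,d\mu(h).
\]

\begin{lemma}\label{gamma}
Let $\nu=\frac12\min\{1,sq\}$ and $0<\rho\le\frac12$. For almost every $x\in B_2$,
\[
\Gamma u(x)\le C\rho^\nu\G_1u(x)+C\rho^{-n-sq}\T(u).
\]
\end{lemma}

\begin{proof}
Choose $\tau$ with $\max\{0,-\theta\}<\tau<\min\{q-1,1-\theta\}$. By \eqref{dy} and \eqref{osc}, inequality \eqref{point} holds with $H=C\rho^\theta\G_1u(x)+C\rho^{1-q-n}\T(u)$. The region $|h|<\rho$ thus contributes at most
\[
C\sum_jr_j^{1-sq}\,2^{j\tau}r_j^{q-1}H=C\sum_j2^{j\tau}r_j^{1-\theta}H\le C\rho^{1-\theta}H .
\]
Taking $j=0$ in \eqref{point} gives $|u(x)|^{q-1}\le C\rho^{q-1}H$. Since $\min\{1,|h|\}\le|h|^\nu$, the region $|h|\ge\rho$ contributes at most $C\rho^{\nu-\theta}H+C\rho^{-n-sq}\T(u)$. Adding the two bounds proves the lemma.
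\end{proof}

\section{Maximal regularity for square integrable data}\label{sec3}

\subsection{An identity on parallelograms}

Define
\[
W_u(x,h,k)=\delta_k[J(\delta_hu)](x)\;\delta_h[J(\delta_ku)](x).
\]
With $D=\delta_h\delta_ku(x)$, the two factors are $J(\delta_hu+D)-J(\delta_hu)$ and $J(\delta_ku+D)-J(\delta_ku)$. Both have the sign of $D$. Hence
\begin{equation}\label{W}
0\le W_u\approx\phi_{|\delta_hu|}(|D|)\,\phi_{|\delta_ku|}(|D|).
\end{equation}

Call $X(x,h)$ a \emph{flux} if $X(x+h,-h)=-X(x,h)$, and put $\D X(x)=-2\int X(x,h)\,d\mu(h)$. Under absolute convergence, $\int\varphi\,\D X\,dx=\iint X\,\delta_h\varphi\,d\mu\,dx$. Given $0\le\eta\le1$, set
\begin{gather*}
\Psi(x,h,k)=\eta(x)\eta(x+h)\eta(x+k)\eta(x+h+k),\\
Q(X,Y)=\iiint\Psi\,\delta_kX(x,h)\,\delta_hY(x,k)\,d\mu(h)\,d\mu(k)\,dx,
\end{gather*}
where the differences act on $x$.

\begin{lemma}\label{sym}
If $X,Y$ are fluxes and $\Psi X(x,h)Y(x,k)$ is integrable, then
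\[
Q(X,Y)=4\iiint\Psi\,X(x,h)Y(x,k)\,d\mu(h)\,d\mu(k)\,dx .
\]
In particular, $Q(X,Y)=\int\D X\,\D Y\,dx$ when $\eta\equiv1$.
\end{lemma}

\begin{proof}
Expand the product in $Q$ into four terms. The substitutions $(x,h,k)\mapsto(x+h,-h,k)$ and $(x,h,k)\mapsto(x+k,h,-k)$ preserve $\Psi$ and the measure. By the flux property, these substitutions and their composition turn the other three terms into $X(x,h)Y(x,k)$.
\end{proof}

For $i\ge2$ let $J_i$ be the odd function with $J_i'=J'\chi_{\{1/i<|t|<i\}}$. It is bounded and Lipschitz, and it vanishes near $0$. Given $u$ and $\varrho\in\{1,\infty\}$, consider the fluxes
\[
X_\eps=J(\delta_hu)\chi_{\{|h|>\eps\}},\qquad Y_i=J_i(\delta_hu)\chi_{\{1/i<|h|<\varrho\}} .
\]
The increments of $J_i$ have the same sign as those of $J$, and their size increases with $i$ to that of the increments of $J$. So for $\eps<1/i$,
\begin{equation}\label{order}
0\le Q(Y_i,Y_i)\le Q(X_\eps,Y_i)\nearrow\iiint_{|k|<\varrho}\Psi W_u\,d\mu(h)\,d\mu(k)\,dx
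\end{equation}
as $\eps\to0$ and then $i\to\infty$.

When $\varrho=\infty$ we write $\B_iu=\D Y_i$. If $u$ has finite energy, then so does $\B_iu$. Moreover $\B_iu\in L^1\cap L^\infty$, because $|J_i(t)|\le C_i\min\{1,|t|^q\}$. By dominated convergence, $\B_iu\to(-\Delta_q)^su$ in distributions.

\begin{proposition}\label{bochner}
If $u$ has finite energy, then
\[
\|\B_iu\|_{L^2}^2\le\iiint W_u\,d\mu(h)\,d\mu(k)\,dx .
\]
If in addition $\mathcal Lu=f\in L^2(\R^n)$, then the right-hand side is at most $\|f\|_{L^2}^2$.
\end{proposition}

\begin{proof}
Take $\eta\equiv1$ and $\varrho=\infty$. Lemma \ref{sym} applies, since $\int|X_\eps|\,d\mu\in L^{q'}$ and $\int|Y_i|\,d\mu\in L^1\cap L^\infty$. It gives $\|\B_iu\|_{L^2}^2=Q(Y_i,Y_i)$, so the first claim follows from \eqref{order}.

For the second, test the equation with $\B_iu$. The nonlocal term equals $\lim_{\eps\to0}Q(X_\eps,Y_i)$. If $A>0$, put $Z=|\nabla u|^{p-2}\nabla u$. The local term is $A$ times
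\[
\int Z\cdot\nabla\B_iu\,dx=\iint_{|k|>1/i}J_i'(\delta_ku)\,\delta_kZ\cdot\delta_k\nabla u\,d\mu(k)\,dx\ge0 .
\]
Hence
\[
\|\B_iu\|_{L^2}^2\le\lim_{\eps\to0}Q(X_\eps,Y_i)\le\|f\|_{L^2}\|\B_iu\|_{L^2}.
\]
Thus $\|\B_iu\|_{L^2}\le\|f\|_{L^2}$, and the middle term is at most $\|f\|_{L^2}^2$. Let $i\to\infty$.
\end{proof}

For $A=0$, the proposition and weak lower semicontinuity give the identity
\begin{equation}\label{identity}
\|(-\Delta_q)^su\|_{L^2}^2=\iiint W_u\,d\mu(h)\,d\mu(k)\,dx,
\end{equation}
in which one side is finite if and only if the other is.

\subsection{Estimates for the square function}

The weights in \eqref{W} degenerate or blow up on some parallelograms. The next lemma shows that these parallelograms can be ignored. Put
\[
b_u(x,r)=r^{-\theta}\beta_u(x,r),\qquad \omega(x,r)=r^{-sq}\Big(\fint_{B_{6r}(x)}\fint_{B_{6r}}\fint_{B_{6r}}W_u\,dh\,dk\,dy\Big)^{1/2}.
\]

\begin{lemma}\label{coercive}
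If $u\in L^{q-1}(B_{18r}(x))$, then $b_u(x,r)\le\frac12b_u(x,18r)+C\omega(x,r)$.
\end{lemma}

\begin{proof}
Replacing $u$ by $u(x+r\,\cdot)/r$, we may assume $x=0$ and $r=1$. Let $\ell_0$ be a minimizer for $\bar\beta=\beta_u(0,18)$, and put $a=|\nabla\ell_0|$ and $w=u-\ell_0$. For $(y,h,k)\in B_6^3$ let $D=\delta_h\delta_ku(y)=\delta_h\delta_kw(y)$, and let $w^*$ be the sum of the values of $|w|$ at the four vertices. Then $|D|\le w^*$, and
\begin{equation}\label{wstar}
\fint_{B_6}\phi_a(w^*)\,dy\le C\bar\beta\quad\text{for each fixed }(h,k).
\end{equation}
Let $0<\kappa<1$ and divide $B_6^3$ into three parts.

On the first part, $|D|\le\kappa w^*$. There $\phi_a(|D|)\le\kappa^{q_0}\phi_a(w^*)$.

On the second part, $\min\{|\nabla\ell_0\cdot h|,|\nabla\ell_0\cdot k|\}<\kappa a$. This condition involves only $(h,k)$ and holds for a proportion at most $C\kappa$ of them. By \eqref{wstar}, this part contributes at most $C\kappa\bar\beta$ to the average of $\phi_a(|D|)$.

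On the remaining part, $|\delta_hu-\nabla\ell_0\cdot h|\le w^*\le|D|/\kappa$ and $\kappa a\le|\nabla\ell_0\cdot h|\le6a$. So $|\delta_hu|+|D|$ is comparable to $a+|D|$, with constants depending on $\kappa$. The same holds for $k$, and \eqref{W} gives $\phi_a(|D|)\le C_\kappa W_u^{1/2}$.

Consequently the average $\Theta$ of $\phi_a(|D|)$ over $B_6^3$ satisfies
\[
\Theta\le C\bar\beta\qquad\text{and}\qquad\Theta\le C\kappa^{q_0}\bar\beta+C_\kappa\,\omega(0,1).
\]
Lemma \ref{whitney} provides an affine $\ell_1$ with $\fint_{B_1}\phi_a(|w-\ell_1|)\le C\Theta$. Then $\fint_{B_1}\phi_a(|\ell_1|)\le C\bar\beta$, and hence $\phi_a(|\nabla\ell_1|)\le C\bar\beta$. We use $\ell_0+\ell_1$ as a competitor and change the shift by Lemma \ref{phi}(iii):
\[
\beta_u(0,1)\le C_\eps\Theta+C\eps\bar\beta .
\]
Choose first $\eps$ and then $\kappa$ so that the total coefficient of $\bar\beta$ is at most $\frac12 18^{-\theta}$.
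\end{proof}

Square the inequality of Lemma \ref{coercive}, integrate over $r_0<r<R$, absorb, and let $r_0\to0$. This gives
\begin{equation}\label{absorb}
\G_Ru(x)^2\le C\int_0^R\omega(x,r)^2\frac{dr}r+C\int_R^{18R}b_u(x,r)^2\frac{dr}r .
\end{equation}
The competitor $\ell=0$ shows that
\begin{equation}\label{trivial}
b_u(x,r)\le r^{-sq}\fint_{B_r(x)}|u|^{q-1}dy .
\end{equation}
In particular, if $u\in L^{q-1}_{sq}(\R^n)$, the last term of \eqref{absorb} tends to $0$ as $R\to\infty$. When $\omega^2$ is integrated with respect to $dx\,dr/r$, each triple $(y,h,k)$ receives a weight at most
\begin{equation}\label{weight}
C\int_{\max\{|h|,|k|\}/6}^\infty r^{-2n-2sq}\frac{dr}r\le C|h|^{-n-sq}|k|^{-n-sq}.
\end{equation}
Together with Proposition \ref{bochner}, this proves the following.

\begin{proposition}\label{globalL2}
If $u$ has finite energy and $\mathcal Lu=f\in L^2(\R^n)$, then $\|\G_\infty u\|_{L^2}\le C\|f\|_{L^2}$ and $\|\B_iu\|_{L^2}\le\|f\|_{L^2}$.
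\end{proposition}

We need the interior version only for bounded data.

\begin{proposition}\label{localL2}
Let $v\in W^{s,q}(B_4)\cap L^{q-1}_{sq}(\R^n)$ be a weak solution of $(-\Delta_q)^sv=g$ in $B_2$, with $g\in L^\infty(B_2)$. Then
\[
\|\G_1v\|_{L^2(B_1)}\le C\|g\|_{L^2(B_2)}+C\,\T(v).
\]
\end{proposition}

\begin{proof}
\textbf{Step 1: $\Gamma v\in L^2_{\loc}(B_2)$.} If $q\le2$, H\"older's inequality gives $\Gamma v\in L^{q'}(B_2)$, and $q'\ge2$. If $q>2$, then by \cite[Theorem 1.4]{BLS18} weak solutions with bounded right-hand side are in $C^\alpha_{\loc}$ for every $\alpha<\min\{1,sq/(q-1)\}$. We may choose $\alpha$ with $\alpha(q-1)+1>sq$, so $\Gamma v$ is locally bounded.

\textbf{Step 2: Energy estimate.} Let $1\le t<t'\le7/4$ and $d=(t'-t)/2$. Take $\eta\in C_0^\infty(B_{t'};[0,1])$ with $\eta=1$ on $B_{t+d}$ and $d|\nabla\eta|+d^2|D^2\eta|\le C$. Since $\Psi(x,h,0)=\eta(x)^2\eta(x+h)^2$, we can write
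\begin{gather*}
\Psi=\eta^4+\eta^2\delta_h(\eta^2)+\eta^2\delta_k(\eta^2)+\mathcal R,\\
|\mathcal R|\le Cd^{-2}\eta(x)\min\{1,|h|\}\min\{1,|k|\}.
\end{gather*}
Form $X_\eps$ and $Y_i$ from $v$ with $\varrho=1$, and put $\D'X=-2\int X\,\delta_h(\eta^2)\,d\mu(h)$. For $X\in\{X_\eps,Y_i\}$ we have $|\D'X|\le Cd^{-1}\Gamma v$, and Lemma \ref{sym} gives
\begin{multline*}
\Big|Q(X,Y_i)-\int\big(\eta^4\D X\,\D Y_i+\eta^2\D'X\,\D Y_i+\eta^2\D X\,\D'Y_i\big)dx\Big|\\
\le Cd^{-2}\|\Gamma v\|_{L^2(B_{t'})}^2 .
\end{multline*}
The functions $\eta^4\D Y_i$ and $\eta^2\D'Y_i$ are admissible test functions. So in the limit $\eps\to0$ the factor $\D X_\eps$ is replaced by $g$. Put
\[
U=\|\eta^2\D Y_i\|_{L^2}<\infty,\qquad N=\|g\|_{L^2(B_2)}+d^{-1}\|\Gamma v\|_{L^2(B_{t'})}.
\]
By \eqref{order},
\[
U^2-CUN-CN^2\le Q(Y_i,Y_i)\le\lim_{\eps\to0}Q(X_\eps,Y_i)\le CUN+CN^2 .
\]
Hence $U\le CN$. Letting $i\to\infty$, we obtain
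\[
\iiint_{|k|<1}\Psi W_v\,d\mu(h)\,d\mu(k)\,dx\le CN^2 .
\]

\textbf{Step 3: Absorption.} If $x\in B_t$ and $r\le d/18$, every parallelogram occurring in $\omega(x,r)$ has $\Psi=1$ and $|k|<1$. Use \eqref{absorb} with $R=d/18$, then \eqref{weight}, and bound the larger scales by \eqref{trivial}. The result is
\[
\|\G_1v\|_{L^2(B_t)}\le C\|g\|_{L^2(B_2)}+Cd^{-1}\|\Gamma v\|_{L^2(B_{t'})}+Cd^{-n-sq}\T(v).
\]
By Step 1 it follows that $\G_1v\in L^2(B_{3/2})$. Now apply Lemma \ref{gamma}, with $\rho^\nu$ a small multiple of $d$. For $1\le t<t'\le3/2$ and some $\gamma=\gamma(n,s,q)$ we get
\[
\|\G_1v\|_{L^2(B_t)}\le\tfrac12\|\G_1v\|_{L^2(B_{t'})}+C\|g\|_{L^2(B_2)}+C(t'-t)^{-\gamma}\T(v).
\]
The usual iteration lemma \cite[Lemma 6.1]{G03} completes the proof.
\end{proof}

\section{Maximal regularity for data below $L^2$}\label{sec4}

\subsection{Level set estimates}

We treat two situations together.
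\begin{itemize}
\item In the \emph{global case}, $u$ is as in Theorem \ref{th3} and $\mathcal U=\R^n$.
\item In the \emph{interior case}, $u$ is as in Theorem \ref{th2} with $x_0=0$ and $R=1$, and $\mathcal U=B_2$.
\end{itemize}
Let $\mathcal X$ be the space of integrable functions of finite energy that vanish outside $\mathcal U$. For $\lambda>0$ let $z$ minimize over $\mathcal X$ the functional
\[
\frac Ap\int\big(|\nabla(u-z)|^p-|\nabla u|^p\big)dx+\frac1q\iint\big(|\delta_h(u-z)|^q-|\delta_hu|^q\big)d\mu\,dx+\lambda\int|z|\,dx .
\]
A minimizer exists by the direct method. In the interior case, note that $u\in W^{s,q}(B_4)$. The pairs with one point outside $B_4$ contribute a convex term that is continuous in $L^q(B_2)$ and bounded below by $-C\int_{B_2}(|u|^{q-1}+\T(u))|z|$. Put
\begin{gather*}
v=u-z,\qquad E=\{z\ne0\},\qquad G(x,h)=J(\delta_hu(x))-J(\delta_hv(x)),\\
F(\lambda)=\int_{\mathcal U\cap\{|f|>\lambda/2\}}|f|\,dx,\qquad f_\lambda=f\chi_{\mathcal U\cap\{|f|\le\lambda/2\}} .
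\end{gather*}

\begin{lemma}\label{CZ}
We have $\mathcal Lv=g$ in $\mathcal U$, where $|g|\le\lambda$, and
\begin{gather}
\lambda|E|+\int_{\R^n\setminus E}\int|G|\,d\mu(h)\,dx\le CF(\lambda),\label{kato}\\
\|g\|_{L^2(\mathcal U)}^2\le C\lambda F(\lambda)+C\|f_\lambda\|_{L^2}^2 .\label{good}
\end{gather}
In the interior case, moreover, $\T(v)\le C\T(u)+C\|f\|_{L^1(B_2)}$.
\end{lemma}

\begin{proof}
Minimality gives $|\langle\mathcal Lv,\varphi\rangle|\le\lambda\|\varphi\|_{L^1}$ for all $\varphi\in\mathcal X$. So this functional is represented by some $g$ with $|g|\le\lambda$. The variations $(1+t)z$ give $\int gz=\lambda\int|z|$, whence $g=\lambda\operatorname{sgn}z$ on $E$.

Let $\psi_\eps=\max\{-1,\min\{1,z/\eps\}\}$. Then
\begin{equation}\label{Ieps}
I_\eps:=\langle\mathcal Lu-\mathcal Lv,\psi_\eps\rangle\le\int(|f|-\lambda)|\psi_\eps|\,dx\le F(\lambda)-\frac\lambda2\int|\psi_\eps|\,dx .
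\end{equation}
Both integrands in $I_\eps$ are nonnegative, by monotonicity. If $x\notin E$ and $x+h\in E$, then $G\,\delta_h\psi_\eps\to|G|$ as $\eps\to0$. If neither point is in $E$, then $G=0$. Thus Fatou's lemma gives \eqref{kato}.

Next take $\varphi\in C_0^\infty(\mathcal U)$ with $|\varphi|\le1$, and test $\mathcal Lu-\mathcal Lv=f-g$ with $\varphi\chi_\eps$, where $\chi_\eps=1-|\psi_\eps|$. We have
\[
\delta_h(\varphi\chi_\eps)=\varphi(x+h)\,\delta_h\chi_\eps+\chi_\eps(x)\,\delta_h\varphi,
\]
and similarly for the gradient. The terms in which $\chi_\eps$ is differentiated are bounded by $I_\eps\le F(\lambda)$. In the other terms, $\chi_\eps$ converges boundedly to the indicator of $\R^n\setminus E$. The local one then vanishes, as $\nabla z=0$ almost everywhere outside $E$. The nonlocal one is at most $CF(\lambda)$ by \eqref{kato}. Hence $\|f-g\|_{L^1(\mathcal U\setminus E)}\le CF(\lambda)$, and so $\|f_\lambda-g\|_{L^1(\mathcal U\setminus E)}\le CF(\lambda)$. Now \eqref{good} follows from $g^2\le2f_\lambda^2+4\lambda|g-f_\lambda|$ on $\mathcal U\setminus E$ and $g^2=\lambda^2$ on $E$.

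Finally, in the interior case let $x\in B_3\setminus B_2$ and $y\in B_2$. Then $v(x)=u(x)$, so
\[
|v(y)|^{q-1}\le C\big(|G(x,y-x)|+|u(x)|^{q-1}+|u(y)|^{q-1}\big).
\]
Integrating in $x$ and $y$ and using \eqref{kato}, we obtain the bound for $\T(v)$.
\end{proof}

Let $E^*$ be the set of points $x$ such that $|E\cap B_r(x)|>\frac12|B_r|$ for some $r>0$. By the maximal theorem, $|E^*|\le C|E|$.

\begin{lemma}\label{bad}
There is a function $K\ge0$ with $\|K\|_{L^1(\R^n)}\le CF(\lambda)$ such that
\[
\G_Ru(x)\le C\G_Rv(x)+K(x)\quad\text{for all }x\notin E^*\text{ and }0<R\le\infty .
\]
\end{lemma}

\begin{proof}
Put
\[
\kappa(x,r)=r^{-sq}\fint_{B_r(x)}\fint_{B_r(x)}\chi_{\R^n\setminus E}(x')\,|G(x',y-x')|\,dx'\,dy .
\]
We claim that $b_u(x,r)\le Cb_v(x,r)+C\kappa(x,r)$ for $x\notin E^*$. By scaling we may take $r=1$. Write $B=B_1(x)$, let $\ell$ be a minimizer for $\beta_v(x,1)$, and put $a=|\nabla\ell|$ and $w=v-\ell$.

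Fix $y\in B$. For a small $c=c(n)$, the slab $\{x'\in B:|\ell(x')-\ell(y)|<ca\}$ has measure at most $|B|/4$. Hence there is a set of points $x'\in B\setminus E$, of measure at least $|B|/4$, for which $\alpha=|\ell(y)-\ell(x')|$ lies in $[ca,2a]$. For these points $\phi_\alpha\approx\phi_a$. The number $\alpha'=|v(y)-v(x')|$ satisfies $|\alpha-\alpha'|\le|w(y)|+|w(x')|$. Since $z(x')=0$, Lemma \ref{phi}(ii) gives $\phi_{\alpha'}(|z(y)|)\approx|G(x',y-x')|$. By Lemma \ref{phi}(iii),
\[
\phi_a(|z(y)|)\le C|G(x',y-x')|+C\phi_a(|w(y)|)+C\phi_a(|w(x')|).
\]
Average over these $x'$ and then over $y$. Since $u-\ell=w+z$, the claim follows.

As $\kappa(x,r)\le C\kappa(x,r')$ for $r\le r'\le2r$, we have
\[
\Big(\int_0^\infty\kappa(x,r)^2\frac{dr}r\Big)^{1/2}\le C\int_0^\infty\kappa(x,r)\frac{dr}r .
\]
Let $K(x)$ be a suitable multiple of the right-hand side. When $K$ is integrated in $x$, each pair $(x',y)$ receives a weight at most $C\int_{|x'-y|/2}^\infty r^{-n-sq}\,dr/r=C|x'-y|^{-n-sq}$. So \eqref{kato} gives $\|K\|_{L^1}\le CF(\lambda)$.
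\end{proof}

In the next two proofs we use that, for $1<m<2$, Fubini's theorem gives
\begin{equation}\label{fubini}
\int_0^\infty\lambda^{m-1}\Big(\frac{F(\lambda)}\lambda+\frac{\|f_\lambda\|_{L^2}^2}{\lambda^2}\Big)d\lambda\le C(m)\|f\|_{L^m(\mathcal U)}^m .
\end{equation}

\begin{proof}[Proof of Theorem \ref{th2}]
Replacing $u$ by $u(x_0+R\,\cdot)/R$ multiplies $f$, $\G_Ru$, $\mathcal O_Ru$ and $\T(u;x_0,R)$ by the same factor $R^\theta$. So we may work in the interior case. Put $\lambda_0=\T(u)+\|f\|_{L^1(B_2)}$. By Proposition \ref{localL2} and Lemma \ref{CZ},
\begin{equation}\label{Gv}
\|\G_1v\|_{L^2(B_1)}^2\le C\big(\lambda F(\lambda)+\|f_\lambda\|_{L^2}^2+\lambda_0^2\big).
\end{equation}
Lemma \ref{bad} and Chebyshev's inequality now give
\[
|B_1\cap\{\G_1u>\lambda\}|\le C\Big(\frac{F(\lambda)}\lambda+\frac{\|f_\lambda\|_{L^2}^2}{\lambda^2}+\frac{\lambda_0^2}{\lambda^2}\Big).
\]
For $\lambda\ge\lambda_0$ the right-hand side is at most $C\lambda_0/\lambda$. For $\lambda<\lambda_0$ the left-hand side is at most $|B_1|$. This proves (ii). Integrating against $\lambda^{m-1}$ over $(\lambda_0,\infty)$ and using \eqref{fubini} proves (i) for $m<2$.

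If $m=2$, the right-hand side of \eqref{Gv} is at most $C\|f\|_{L^2(B_2)}^2+C\lambda_0^2$ for every $\lambda$. As $\lambda\to\infty$, both $|E^*|$ and $\|K\|_{L^1}$ tend to $0$. So (i) follows from Lemma \ref{bad} and Fatou's lemma.

For (iii), let $\theta<0$ and use \eqref{osc} with $\rho=1$. For $x\in B_1$,
\[
r_j^{-sq}\inf_c\fint_{B_{r_j}(x)}|u-c|^{q-1}dy\le C2^{-j|\theta|}\T(u)+C\sum_{i\le j}2^{-(j-i)|\theta|}r_i^{-\theta}\beta_i .
\]
Young's inequality for sequences, \eqref{dy} and \eqref{dy0} give $\mathcal O_1u\le C\G_1u+C\T(u)$ on $B_1$.
\end{proof}

\subsection{Sobolev regularity of the stress}

In this subsection $\beta_j(x)=\beta_u(x,2^{-j})$ for $j\in\mathbb Z$. The next lemma does not use the equation.

\begin{lemma}\label{stress}
Let $\theta>0$ and $u\in L^{q-1}_{sq}(\R^n)$. Let $\mathcal N$ be the set of points of approximate continuity of $u$ at which $\G_1u<\infty$. Then $u$ is approximately differentiable at every point of $\mathcal N$, and
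\begin{equation}\label{twopoint}
|\sigma(x)-\sigma(y)|\le C\sum_{i\ge j-1}\big(\beta_i(x)+\beta_i(y)\big)\quad\text{if }x,y\in\mathcal N,\ |x-y|\le2^{-j}.
\end{equation}
Moreover, with $H=\G_1u+\T(u)$, we have for $x,y\in\mathcal N\cap B_1$
\begin{equation}\label{haj}
|\sigma(x)|\le CH(x),\qquad |u(x)-u(y)|\le C|x-y|\big(H(x)+H(y)\big)^{1/(q-1)} .
\end{equation}
\end{lemma}

\begin{proof}
Let $x\in\mathcal N$, and let $\ell_j$ be a minimizer for $\beta_j(x)$, with gradient $\xi_j(x)$. By \eqref{dy}, $\sum_{j\ge0}\beta_j(x)<\infty$. So $\xi_j(x)$ converges to some $\xi$, and
\begin{equation}\label{limit}
|J(\xi)-J(\xi_j(x))|\le C\sum_{i\ge j}\beta_i(x).
\end{equation}
The gradients $\xi_j(x)$, $j\ge0$, are bounded and $\beta_j(x)\to0$. Hence Lemma \ref{two} gives $\ell_{j+1}(x)-\ell_j(x)=o(2^{-j})$, and therefore $\ell_j(x)-u(x)=o(2^{-j})$. For the same reason, $2^j(u-\ell_j)(x+2^{-j}\,\cdot)\to0$ in measure on $B_1$. Thus $\xi$ is the approximate gradient of $u$ at $x$.

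If $|x-y|\le2^{-j}$, the balls $B_{2^{-j}}(x)$ and $B_{2^{-j}}(y)$ lie in $B_{2^{1-j}}(x)$. By \eqref{mono} and Lemma \ref{two}, both $J(\xi_j(x))$ and $J(\xi_j(y))$ are within $C\beta_{j-1}(x)$ of $J(\xi_{j-1}(x))$. With \eqref{limit}, this gives \eqref{twopoint}.

The first bound in \eqref{haj} follows from \eqref{dy}, \eqref{dy0} and \eqref{limit}. For the second, apply \eqref{point} with $\rho=2$ and $\tau=0$ at both points, on balls of radius comparable to $|x-y|$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th1}]
Assume $x_0=0$ and $R=1$. By Theorem \ref{th2} with $R=2$, \eqref{dy} and \eqref{trivial},
\begin{equation}\label{known}
\Big\|\Big(\sum_{i\ge-1}(2^{i\theta}\beta_i)^2\Big)^{1/2}\Big\|_{L^m(B_2)}\le C\|f\|_{L^m(B_4)}+C\T(u).
\end{equation}
Lemma \ref{stress} applies almost everywhere in $B_2$, and it gives $\sigma\in L^m(B_1)$. If $m(q-1)>1$, then \eqref{haj} and Haj{\l}asz's characterization \cite{H96} show that $u\in W^{1,m(q-1)}(B_1)$.

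For almost every $x\in B_1$ and $j\ge0$, inequality \eqref{twopoint} yields
\[
2^{j\theta}\fint_{B_{2^{-j}}(x)}|\sigma(y)-\sigma(x)|\,dy\le C\sum_{i\ge j-1}2^{(j-i)\theta}M(2^{i\theta}\beta_i\chi_{B_2})(x).
\]
By Young's inequality for sequences,
\begin{equation}\label{SM}
S_1\sigma\le C\Big(\sum_{i\ge-1}M(2^{i\theta}\beta_i\chi_{B_2})^2\Big)^{1/2}\quad\text{almost everywhere in }B_1 .
\end{equation}
The Fefferman--Stein inequality \cite{FS71} states that $M$ is bounded on $L^m(\R^n;\ell^2)$ for $1<m<\infty$. Combined with \eqref{known}, it gives the asserted estimate.

Finally, let $\zeta\in C_0^\infty(B_{1/2})$. Separating the radii $r\le\frac12$ from the others and using $0<\theta<1$, we find
\[
S_\infty(\zeta\sigma)\le C_\zeta\chi_{B_1}\big(S_1\sigma+|\sigma|\big)+CM(\zeta\sigma)\in L^m(\R^n).
\]
So $\zeta\sigma\in H^{\theta,m}(\R^n)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th3}]
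We first show that
\begin{equation}\label{GB}
\|\G_\infty u\|_{L^m}+\sup_i\|\B_iu\|_{L^m}\le C\|f\|_{L^m}.
\end{equation}
For $m=2$ this is Proposition \ref{globalL2}. Let $m<2$, and take $v$ as above in the global case. The increments of $J_i$ are dominated by those of $J$, so $|\B_iu-\B_iv|\le2\int|G|\,d\mu(h)$. Proposition \ref{globalL2} applied to $v$, together with Lemmas \ref{CZ} and \ref{bad}, gives
\[
|\{\G_\infty u>\lambda\}|+|\{|\B_iu|>\lambda\}|\le C\Big(\frac{F(\lambda)}\lambda+\frac{\|f_\lambda\|_{L^2}^2}{\lambda^2}\Big).
\]
Now \eqref{fubini} gives \eqref{GB}. Letting $i\to\infty$, we obtain the bound for $(-\Delta_q)^su$. The equation then gives the bound for $A\Delta_pu$. If $\theta>0$, the proof of \eqref{SM}, with all $i\in\mathbb Z$ and no cut-off, yields $\|S_\infty\sigma\|_{L^m}\le C\|\G_\infty u\|_{L^m}$.

Let $A>0$ and $\tilde f=-\Delta_pu\in L^m$. By \cite[Theorem 1]{DKM26}, for $1<m\le2$ every solution of $-\Delta_pu=\tilde f\in L^m_{\loc}$ obtained as a limit of approximations has $|\nabla u|^{p-2}\nabla u\in W^{1,m}_{\loc}$. Our $u$ is such a solution in every ball. Indeed, the mollifications of $\tilde f$ converge in $L^m$ and in $W^{-1,p'}$. Hence the corresponding solutions with the boundary values of $u$ converge to $u$ in $W^{1,p}$ of the ball.
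\end{proof}

\begin{proof}[Proof of Theorem \ref{th4}]
Suppose that $f=(-\Delta_q)^su\in L^2$. Since $2(q-1)>1$, Theorem \ref{th1} gives $u\in W^{1,1}_{\loc}$. By \eqref{twopoint} and Proposition \ref{globalL2},
\[
[\sigma]_{W^{\theta,2}}^2\le C\sum_{j\in\mathbb Z}2^{2j\theta}\Big\|\sum_{i\ge j-1}\beta_i\Big\|_{L^2}^2\le C\|\G_\infty u\|_{L^2}^2\le C\|f\|_{L^2}^2 .
\]

For the converse we estimate the right-hand side of \eqref{identity}. By symmetry we may assume $|k|\le|h|$. Let $a=|\nabla u(x)|$, and let $\Theta$ be the sum of the averages of $|\nabla u-\nabla u(x)|$ over the four sides of the parallelogram. For almost every $(x,h,k)$,
\[
|\delta_hu|\le|h|(a+\Theta),\qquad|\delta_ku|\le|k|(a+\Theta),\qquad|\delta_h\delta_ku|\le|k|\Theta .
\]
Since $q\ge2$, \eqref{W} gives $W_u\le C|h|^{q-2}|k|^q\phi_a(\Theta)^2$, and $\phi_a^2$ is convex. By Jensen's inequality and Lemma \ref{phi}(ii),
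\[
\int W_u\,dx\le C|h|^{q-2}|k|^q\sup_{|y|\le2|h|}\|\delta_y\sigma\|_{L^2}^2\le C|h|^{q-2}|k|^q\fint_{B_{4|h|}}\|\delta_y\sigma\|_{L^2}^2\,dy .
\]
We have $\int_{|k|\le|h|}|k|^q\,d\mu(k)=C|h|^{q-sq}$ and $2q-2-2sq=-2\theta$. Therefore
\[
\iiint W_u\,d\mu(h)\,d\mu(k)\,dx\le C\int|h|^{-n-2\theta}\fint_{B_{4|h|}}\|\delta_y\sigma\|_{L^2}^2\,dy\,dh\le C[\sigma]_{W^{\theta,2}}^2 .
\]
By \eqref{identity}, the proof is complete.
\end{proof}

\begin{remark}\label{sola}\rm
Let $u_j$ be weak solutions with $A=0$ and data $f_j$, and suppose that $u_j\to u$ almost everywhere with $\T(u_j)$ bounded. Then $\beta_u\le\liminf_j\beta_{u_j}$. Indeed, along a subsequence on which $\beta_{u_j}(x,r)$ is bounded, Egorov's theorem and the proof of Lemma \ref{two} show that the minimizing affine functions are bounded, and Fatou's lemma applies.

Consequently, Theorems \ref{th1} and \ref{th2} hold for $u$, with each right-hand side replaced by its lower limit. This covers solutions obtained as limits of approximations in the sense of \cite{KMS15}. In particular, let $f$ be a finite measure and $sq>q-1$. Then $\G_Ru$ is locally in weak $L^1$, and by \eqref{twopoint}
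\[
|\sigma(x)-\sigma(y)|\le C|x-y|^{\theta}\big(\G_Ru(x)+\G_Ru(y)\big)
\]
for almost all $x,y\in B_R(x_0)$ with $|x-y|\le R/8$.
\end{remark}

\end{document}
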